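# Mapping class group orbits of hyperbolic surfaces with one branch point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the representations of a closed surface group of any genus $g\ge2$ into $\mathrm{PSL}(2,\mathbb R)$ with Euler class $3-2g$. We prove that each of their mapping class group orbits is either closed or dense, and we classify the invariant Radon measures. Apart from countably many conjugacy classes with algebraic traces, dense image implies dense orbit.

## Introduction

Fix a closed oriented surface $S$ whose genus $g$ is at least $2$. Write $\Gamma=\pi_1(S)$, and let $G=\mathrm{PSL}(2,\mathbb R)$ act on the hyperbolic plane $\mathbb H$. The *volume* of a representation $\rho:\Gamma\to G$ is $-2\pi$ times its Euler class. The conjugacy classes with a given non-zero volume form a connected symplectic manifold of dimension $6g-6$ [Gol84, Gol88], on which the mapping class group $\mathrm{MCG}(S)$ acts. In volume $\pm2\pi(2g-2)$ this is Teichmüller space, and the action is proper. Goldman conjectured that it is ergodic on the other components [Gol06].

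Ergodicity concerns almost every orbit. To study a given representation, one needs the closure of its own orbit. Deroin and Tholozan [DT] point to such a description as the missing step in the dynamical approach to Goldman's geometrisation conjecture. For periods of translation surfaces, it is provided by Ratner's theorem [Kap]. There is no homogeneous structure here, but the analogy suggests the following.

**Conjecture 1.** *In a component of non-zero, non-extremal volume, every orbit of $\mathrm{MCG}(S)$ is closed or dense.*

We prove this, in every genus, for the component $\mathfrak X$ of volume $2\pi(2g-3)$. By [DT], its points are the holonomies of hyperbolic metrics with one branch point. A *curve* will always be an essential simple closed curve. It is *irrational* for $\rho$ if its image is elliptic of infinite order.

**Main Theorem.** *Let $[\rho]\in\mathfrak X$.*

1. *If $\rho$ has an irrational curve, its orbit is dense in $\mathfrak X$.*
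2. *Otherwise its orbit is closed and discrete. In this case, either $\rho(\Gamma)$ is a cocompact lattice, or $[\rho]$ is one of countably many classes whose traces are all algebraic.*

*Every faithful representation is in the first case.*

**Corollary.** *Every invariant Radon measure on $\mathfrak X$ is the sum of a multiple of the symplectic measure and a measure carried by closed orbits. Up to scale, the ergodic ones are the symplectic measure and the counting measures of closed orbits.*

The countable exception cannot be removed in genus $2$ (Remark 7.3). We do not know whether it occurs in higher genus, and we do not prove Conjecture 1 for smaller volumes.

### 0.1. Three ingredients

The first ingredient is dynamical. Dehn twists along one irrational curve make the orbit closure open (Section 2). The real problem is therefore to understand the representations whose elliptic curves have bounded order. We show that these finite orders make the representation rigid, unless its image is discrete (Theorem 7.1). This requires many elliptic curves, whereas a priori there may be none.

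The second ingredient is Hodge-theoretic. Moving the branch point gives a complex curve $\mathcal L$ of surfaces with the same holonomy. Over it, the tangent space to $\mathfrak X$ carries a variation of Hodge structure of weight $3$, whose middle Higgs field is an isomorphism of line bundles. A maximum principle shows that a tangent vector either comes from a Fuchsian group or grows exponentially on a whole half-plane of $\mathcal L$ (Section 6). A vector that preserves the elliptic angles stays bounded where an elliptic curve is pinched, so its half-plane contains no such degeneration.

The third ingredient is the integral lattice in cohomology. Along $\mathcal L$, the derivative of the Hodge norm of a real class is a perfect square, so this norm has no local minimum unless it is constant. Minimising over integral classes shows that every half-plane contains a degeneration (Section 5). Sections 3 and 4 classify the degenerations.

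### 0.2. Notes and references

Orbit closures have been classified in several compact settings, among them $\mathrm{SU}(2)$ character varieties [PX] and the Deroin–Tholozan components of punctured spheres [BFM]. Invariant measures on the latter are classified in [BM].

For closed surfaces and $G$, the results we know concern generic orbits. Ergodicity is due to Marché and Wolff in genus $2$ and Euler class $\pm1$ [MW]. For $g\ge3$ it is due to Lin in Euler class $0$ [Lin], and to Wan when the Euler class has absolute value at most $g-1$ [Wan]. The Corollary includes ergodicity on $\mathfrak X$. Faraco [Far] asks which orbits accumulate on discrete representations, and the Main Theorem answers this in $\mathfrak X$.

Section 2 adapts the twisting arguments of [GX] and [MW, §6]. Branch points are moved as in [CDF], and Lin [Lin] already uses the fact that only elliptic curves obstruct this motion. Section 6 is inspired by Filip's work on variations with Hodge numbers $(1,1,1,1)$ [Fil]. The minimum principle of Section 5 is an infinitesimal form of the absence of true branch points on area-minimising surfaces in dimension three [Oss, GOR].

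## 1. Preliminaries on volume and traces

This section collects the facts on subsurfaces that we use. Subsurfaces are essential, and a curve is called elliptic, parabolic or hyperbolic when its image is.

### 1.1. Volume and defect

Let $\Sigma$ be a compact oriented surface with $\chi(\Sigma)<0$. The volume of representations of $\pi_1(\Sigma)$ has the following properties [BIW, Gol03].

- **(P1)** It is continuous, additive under cutting along curves, and at most $2\pi|\chi(\Sigma)|$ in absolute value. It vanishes if the image fixes a point of $\mathbb H$. Modulo $2\pi$, it is minus the sum of the angles of the elliptic boundary curves.
- **(P2)** It equals $2\pi|\chi(\Sigma)|$ exactly for the holonomies of complete, positively oriented hyperbolic metrics on the interior of $\Sigma$.
- **(P3)** Suppose $\Sigma$ is planar with no elliptic boundary curve. Lift each boundary holonomy to a homeomorphism of $\mathbb R$ with fixed points. The product of these lifts is the translation by $\pm\mathrm{Vol}$. In particular, the lifts to $\mathrm{SL}(2,\mathbb R)$ with positive trace have product $(-1)^{\mathrm{Vol}/2\pi}$.
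- **(P4)** Suppose $\Sigma$ is a one-holed torus, and let $\tau$ be the trace of the commutator. The volume vanishes if and only if $\tau\ge2$. This holds whenever some non-separating curve is not hyperbolic, and such a curve exists if $2<\tau<18$. Finally, $\tau=2$ if and only if the image fixes a point of $\mathbb H\cup\partial\mathbb H$.

The *defect* of $\Sigma$ is $2\pi|\chi(\Sigma)|-\mathrm{Vol}\ge0$. For $[\rho]\in\mathfrak X$, the defects of the pieces of any decomposition of $S$ add up to $2\pi$.

It follows that **no curve has trivial image**. Indeed, both sides of a trivial separating curve would have defect at least $2\pi$, and a trivial non-separating curve lies in a one-holed torus with trivial boundary.

Since the volume is non-zero, $\rho(\Gamma)$ is dense or is a cocompact lattice. By Selberg's lemma, its elements of finite order have only finitely many traces.

### 1.2. Four-holed spheres

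Let $Q\subset S$ be a four-holed sphere of volume $2\pi$ with no elliptic boundary curve. By (P3), its boundary holonomies have lifts of trace at least $2$ with $C_1C_2C_3C_4=-1$. Let $(g_t)$ be a one-parameter group with $g_1=\pm C_1C_2$, and put
$$y(t)=\operatorname{tr}(C_2\,g_tC_3g_t^{-1}).$$
For $n\in\mathbb Z$, the number $y(n)$ is the trace of a curve, obtained from $C_2C_3$ by Dehn twists.

**Lemma 1.1.** *If one orbit of $(g_t)$ in $\partial\mathbb H$ contains a fixed point of each $C_i$, then $y$ takes a value $\ge2$ and a value $\le-2$.*

*Proof.* Two matrices with positive eigenvalues and a common eigenvector have a product of trace at least $2$. For some $t$ this applies to $C_2$ and $g_tC_3g_t^{-1}$. For another $t$ it applies to $g_tC_4g_t^{-1}$ and $C_1$, whose product has trace $-y(t)$. ∎

## 2. Twisting along an irrational curve

Where a curve $\gamma$ is elliptic, its twist flow [Gol86] is an analytic circle action. It is the Hamiltonian flow of the angle of $\gamma$, and the Dehn twist along $\gamma$ rotates each circle by that angle. So if $\gamma$ is irrational for $\rho$, the circle through $[\rho]$ lies in the orbit closure of $[\rho]$.

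**Proposition 2.1.** *If $[\rho]\in\mathfrak X$ has an irrational curve, the twist vectors of its irrational curves span $T_{[\rho]}\mathfrak X$.*

*Proof.* We first find a non-separating irrational curve. Suppose the given one is separating. By (P2), both sides have positive defect, so both have defect less than $2\pi$. Every one-holed torus on either side therefore has positive volume. By (P4), the non-separating curves on either side are hyperbolic.

On each side, take an adjacent pair of pants whose other two boundary curves are non-separating. Their union is a four-holed sphere $Q$. The remaining pieces have defect in $2\pi\mathbb Z$, hence zero, so $Q$ has volume $2\pi$. Lemma 1.1 applies, since a rotation group is transitive on $\partial\mathbb H$. As the rotation is irrational, the traces $y(n)$ are dense in $[-2,2]$. They are traces of non-separating curves, and by Selberg's lemma one of these is irrational.

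Now let $a$ be non-separating and irrational, and let $c$ be a tangent vector that annihilates the trace of every irrational curve. By symplectic duality, it suffices to show that $c=0$.

If $b$ meets $a$ once, then near $\rho$ we have $\operatorname{tr}(ba^n)=\operatorname{Re}(ze^{in\theta})$, where $z,\theta$ are smooth and $|z|\ge2$. We have $d\theta(c)=0$. The curve $ba^n$ is irrational for a set of $n$ such that $e^{in\theta}$ is dense in an arc. Hence $dz(c)=0$, and $c$ annihilates $\operatorname{tr}b$.

If $\gamma$ is non-separating and disjoint from $a$, choose $b$ meeting both curves once. Some twist of $b$ along $a$ is irrational and still meets $\gamma$ once. By the previous paragraph, $c$ annihilates $\operatorname{tr}\gamma$ as well.

Choose $2g$ simple based loops that generate $\Gamma$ and are otherwise disjoint, so that $a$ meets one of them once and misses the others. Any one, two or three of them can be smoothed at the base point into a single non-separating curve, which meets $a$ at most once. By the usual trace identities, the traces of these curves generate the character ring of the free group on the $2g$ loops. Since $\rho$ is irreducible, $c=0$. ∎

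**Corollary 2.2.** *If $\rho$ has an irrational curve, its orbit closure is a neighbourhood of $[\rho]$.*

*Proof.* Choose irrational curves $\gamma_1,\dots,\gamma_{6g-6}$ whose twist vectors form a basis, and let $\phi_j$ be their flows. We show by induction that $\phi_j^{t_j}\cdots\phi_1^{t_1}[\rho]$ lies in the orbit closure for all small $t_i$. The angle of $\gamma_j$ is an analytic function of $(t_1,\dots,t_{j-1})$ which is irrational at $0$. It is therefore irrational on a dense set, where we may flow along $\phi_j$. Taking closures completes the induction. ∎

## 3. Small representations of pairs of pants and one-holed tori

For an even integer $N$, let $\mathfrak X_N\subset\mathfrak X$ be the set of classes for which every elliptic curve has order dividing $N$. It is closed and invariant. By Selberg's lemma, $\bigcup_N\mathfrak X_N$ is the set of classes with no irrational curve.

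In this section $[\rho]\in\mathfrak X_N$. The traces of elliptic curves then lie in a finite set, and we show that this forces small representations of subsurfaces to be elementary. The constants depend only on $g$ and $N$.

### 3.1. One-holed tori

**Lemma 3.1.** *If a one-holed torus in $S$ has $\tau>2$ and $\tau$ is close enough to $2$, its holonomy group is infinite dihedral.*

*Proof.* By (P4), there are generators $a,b$ with $u=\operatorname{tr}a\in[-2,2]$. The traces $y_n=\operatorname{tr}(ba^n)$ satisfy
$$y_n^2+y_{n+1}^2-uy_ny_{n+1}=\tau+2-u^2.\tag{3.1}$$
If $|u|=2$, they form, up to sign, an arithmetic progression of step $\sqrt{\tau-2}$. This gives too many values in $(-2,2)$.

So $u=2\cos\theta$ lies in a finite set, and $y_n=R\cos(n\theta+\phi)$ with $R^2=4+4(\tau-2)/(4-u^2)$. Let $m$ be the order of $\rho(a)$. As $R$ is close to $2$, we have $|y_n|<2$ outside at most one residue class modulo $m$.

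If $m\ge3$, two consecutive $y_n$ are elliptic traces. Then (3.1) puts $\tau$ in a finite set, which is impossible for $\tau$ close to $2$. Hence $m=2$, and some $ba^n$ is elliptic. The same argument shows that it has order $2$. So the group is generated by two half-turns, which are distinct since $\tau\neq2$. ∎

### 3.2. Pairs of pants

Given $\eta>0$, call a pair of pants in $S$ *thin* if it has volume $0$ and its boundary curves are non-elliptic, with translation lengths less than $\eta$.

**Lemma 3.2.** *For $\eta$ small enough, the holonomy of a thin pair of pants $P$ lies in a one-parameter subgroup. If this subgroup is parabolic, then $P$ is obtained by cutting a one-holed torus with $\tau=2$.*

*Proof.* Let $A_1A_2A_3=1$ be the boundary holonomies. The other pieces of $S$ have defect zero, so they are hyperbolic surfaces by (P2). Suppose the $i$-th boundary curve is adjacent to such a piece. Let $J_i$ be the component of $\partial\mathbb H\setminus\operatorname{Fix}(A_i)$ whose closure contains the limit set of that piece.

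Assume the holonomy is not abelian. We claim that *some $J_k$ contains a fixed point of each of the other two $A_j$.*

Suppose first that two boundary curves are isotopic, so that $P$ lies in a torus with boundary holonomy $A_3$. The torus is not dihedral, since the non-elliptic elements of a dihedral group commute. By Lemma 3.1 it has $\tau=2$. So $A_3$ is parabolic, while $A_1$ and $A_2$ are hyperbolic and share its fixed point. Their other fixed points lie in $J_3$.

Suppose now that no two boundary curves are isotopic. Let $\tilde A_i$ be the lifts of (P3), whose product is the identity. All the adjacent pieces are positively oriented, so we may take $J_i=\{\tilde A_i<\mathrm{id}\}$ for every $i$. In particular the $A_i$ are not all parabolic, which proves the last assertion of the lemma.

Let $Z$ be the set of common fixed points; it has at most one element. If $Z\ne\emptyset$ and some $A_k$ is parabolic, the claim holds as before. Otherwise each $K_i=\partial\mathbb H\setminus(J_i\cup Z)$ is connected and contains a fixed point of $A_i$. The relation $\tilde A_1\tilde A_2\tilde A_3=\mathrm{id}$ shows that each fixed point of $A_j$ outside $Z$ lies in exactly one $J_k$.

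If the claim fails, the assignment $j\mapsto k$ is therefore a well-defined $3$-cycle. For such a pair $(j,k)$, the connected set $K_k$ contains no fixed point of $A_j$, and it contains a fixed point of $A_k$ lying outside $J_j$. Thus $K_k\subsetneq K_j$. Going around the cycle gives a contradiction, and the claim is proved.

By Bers' theorem, the $k$-th boundary curve is adjacent to a hyperbolic pair of pants with bounded boundary lengths. Its union with $P$ satisfies the hypothesis of Lemma 1.1, with $C_1,C_2$ on the side of $P$. Let $t_1,\dots,t_4$ be the traces of $C_1,C_2,C_3,-C_4$, and put $u=\operatorname{tr}C_1C_2$ and $z=\operatorname{tr}C_1C_3$. Fricke's relation reads
$$u^2+y^2+z^2+uyz=(t_1t_2+t_3t_4)u+(t_1t_4+t_2t_3)y+(t_1t_3+t_2t_4)z+4-\sum t_i^2-t_1t_2t_3t_4 .$$
The Dehn twist is the composition of the two involutions exchanging the roots of this equation in $y$ and in $z$.

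When $t_1=t_2=u=2$, the relation becomes $(y+z-t_3-t_4)^2=0$, and both involutions fix every solution. Here $t_1,t_2,u$ tend to $2$ with $\eta$, while $t_3,t_4$ are bounded. So for any $\delta>0$ and $\eta$ small enough,
$$|y(t\pm1)-y(t)|\le\delta\quad\text{whenever }|y(t)|\le2 .$$
By Lemma 1.1, $y$ is non-constant and vanishes at some $t_0$. It solves $y'''=\ell^2y'$, where $\ell<\eta$ is the translation length of $A_k$. Hence $y=O(\delta)$ on $[t_0-1,t_0+1]$, and $y$ is unbounded on $\mathbb Z$. The sequence $y(n)$ thus travels from $O(\delta)$ to $\pm2$ by steps of size at most $\delta$. For small $\delta$ this gives too many elliptic traces. ∎

### 3.3. Infinitesimal constraints

Fix $\eta$ so that both lemmas apply to subsurfaces with boundary lengths less than $\eta$. Let $\mathfrak g$ be the Lie algebra of $G$. Define $V_\rho\subset H^1(\Gamma,\mathfrak g)=T_{[\rho]}\mathfrak X$ as the space of classes $c$ satisfying the following conditions.

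- **(C1)** The restriction of $c$ to every elliptic curve is zero.
- **(C2)** On a thin pair of pants with holonomy in a hyperbolic group $\exp(\mathbb Rv)$, the class $c$ is represented by a cocycle with values in $\mathbb Rv$.
- **(C3)** Suppose a thin pair of pants with parabolic holonomy is obtained by cutting a torus $T$ along $a$. Then $c|_T$ is represented by a cocycle with values in the Lie algebra $\mathfrak b$ of the stabiliser of the fixed point, whose value on $a$ is nilpotent.

These are the tangent spaces to three conditions on a nearby representation $\rho'$:

- the elliptic curve has order dividing $N$;
- the pair of pants has abelian holonomy;
- $T$ has $\tau=2$, and $\rho'(a)$ is parabolic.

Near $\rho$, each condition defines a submanifold of the representation space of the free group concerned, and is given by polynomial equations over $\mathbb Q$.

Each condition holds for all $\rho'$ close to $\rho$ with $[\rho']\in\mathfrak X_N$. This is clear for the first. For the others, a thin pair of pants stays thin, because an elliptic element close to a parabolic one has large order. We then apply Lemmas 3.1 and 3.2, noting that $T$ stays non-dihedral.

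## 4. Moving the branch point

The purpose of this section is to describe the degenerations of a branched surface with fixed holonomy.

### 4.1. The leaf

A *branched surface* $X$ is a complete oriented hyperbolic surface of finite area with a single cone point $p$, of angle $4\pi$. It is closed, except in Section 5. We use the Main Theorem of [DT]: *every class in $\mathfrak X$ is the holonomy of a branched surface.*

Let $f:\tilde X\to\mathbb H$ be the developing map and $x=f(\tilde p)$. Since $\tilde X$ is CAT$(-1)$, each non-trivial $\gamma\in\pi_1(X,p)$ is represented by a unique geodesic loop, of length $l_\gamma$. This loop is a concatenation of *saddle connections*, which meet $p$ only at their ends. For a saddle connection, $l_\gamma=d(x,\rho(\gamma)x)$.

Let $\Gamma_r=\Gamma_r(X)$ be the subgroup generated by the loops shorter than $r$. It is the image of $\pi_1B(p,r/2)$. It is generated by the Delaunay edges shorter than $r$, which are simple saddle connections, disjoint away from $p$. Put
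$$s=\min_\gamma l_\gamma,\qquad s_2=\sup\{r:\Gamma_r\text{ is trivial or cyclic}\}.$$

The ball $B(p,s/2)$ is a double cover of $B(x,s/2)$ branched over $x$. Replacing it by the double cover branched over a nearby point changes $X$ but not its holonomy, and all nearby structures with this holonomy arise in this way [CDF, Appendix].

The *leaf* $\mathcal L$ is the universal cover of the space of marked surfaces reached from $X$ by such moves. It is a Riemann surface, and $x:\mathcal L\to\mathbb H$ is a local biholomorphism. We denote the pulled-back hyperbolic metric by $\mathbf h$. The surfaces form a holomorphic family $\mathcal Y\to\mathcal L$, and $f$ is a holomorphic submersion on $\tilde{\mathcal Y}$. Near $p$ it reads $f=x+z^2$.

Saddle connections persist under small moves, so $s$ and $s_2$ are $2$-Lipschitz. For $X'$ close to $X$, we have $\Gamma_r(X)\subset\Gamma_r(X')$.

If $A=\exp v$ is not elliptic, then $\sinh\frac12d(x,Ax)$ is proportional to the norm $|v|$ of the Killing field at $x$. In turn, $|v|$ is proportional to the hyperbolic cosine of the distance to the axis, or to the exponential of a Busemann function. Hence
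$$|\nabla\log|v||\le1,\qquad\Delta\log|v|=1.\tag{4.1}$$
In particular, $\log s$ is $1$-Lipschitz wherever the shortest loops are not elliptic.

### 4.2. Short loops

For the rest of this section, $[\rho]\in\mathfrak X_N$.

**Lemma 4.1.** *There is $\epsilon=\epsilon(g,N)\in(0,1/10N)$ such that, for $r\le\epsilon$, one of the following holds.*

1. *$\rho(\Gamma_r)$ lies in a non-elliptic one-parameter subgroup, and $\Gamma_r$ is trivial, cyclic, or the group of a thin pair of pants.*
2. *$\Gamma_r$ is cyclic, with elliptic holonomy.*
3. *$\rho(\Gamma_r)$ is infinite dihedral, and $\Gamma_r$ is the group of a one-holed torus with dihedral holonomy or of a pair of pants in such a torus.*

*Proof.* Let $\Sigma$ be the subsurface filled by the Delaunay edges shorter than $r$. We may assume $\chi(\Sigma)<0$. There are finitely many topological types for this graph, and the holonomies of its edges move $x$ by less than $\epsilon$. By (P1), the volume of $\Sigma$ tends to $0$ with $\epsilon$. It lies in $\frac{2\pi}N\mathbb Z$, so it vanishes.

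The defect of $\Sigma$ is at most $2\pi$. So $\chi(\Sigma)=-1$, and the other pieces of $S$ have defect zero. The boundary curves of $\Sigma$ have translation length $O(\epsilon)$.

If $\Sigma$ is a pair of pants with no elliptic boundary curve, Lemma 3.2 gives case 1. If it has an elliptic boundary curve, (P2) shows that this curve is glued to another boundary curve of $\Sigma$, forming a torus $T$. If $\Sigma$ is a torus, put $T=\Sigma$.

By Lemma 3.1, it remains to exclude $\tau=2$ for $T$. In that case the holonomy of $T$ is non-abelian and fixes a point at infinity. It has no elliptic element, so $\Sigma=T$. One of the short edges is then non-separating and hyperbolic. Cutting along it gives a thin pair of pants with non-abelian holonomy, which contradicts Lemma 3.2. ∎

When $\Gamma_r$ is not cyclic, glue the isotopic boundary curves of $\Sigma$, if any, and call the result its *hull*. Since $\chi(\Sigma)=-1$ and $\Gamma_r$ can only jump up, the hull is locally constant on $\mathcal L$.

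Suppose the hull is dihedral, with shortest translation length $\ell$. Any non-cyclic $\Gamma_{r'}$ with $r'\le r$ has a translation shorter than $2r'$ in its image. Hence
$$s_2\ge\ell/2.\tag{4.2}$$

**Lemma 4.2.** *Suppose case 2 holds for $r$, and $s$ is small enough in terms of $r$ and $N$. Use the disc model centred at the elliptic fixed point. Then $p$ lies in an annulus of $X$ of the form*
$$A=\{\zeta\in\mathbb C^*:|f|\le r/10\},\qquad f=\kappa\,\zeta^{-\alpha}(\zeta-1),$$
*where $\alpha\in\frac1N\mathbb Z\cap(0,1)$ and $|\kappa|$ is comparable to $s$. Moving $x$ straight towards $0$ leaves $X\setminus A$ unchanged.*

*Proof.* The function $|f|$ is well defined on $B(p,r/2)$, and $|x|$ is comparable to $s$. Let $A$ be the subset of this ball where $|f|\le r/10$. It is compact, star-shaped about $p$, and contains the shortest loop. Its boundary is convex, so by Gauss–Bonnet no component of its complement is a disc. Hence $A$ is an annulus.

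Cap off both boundary circles by extending $f$ until $|f|=\infty$. We obtain a sphere on which $df/f$ has simple poles at the two added points and a single zero, at $p$. So it has exactly one other pole, which is a simple zero of $f$. This gives the formula. As $x$ moves towards $0$, all the surgeries take place inside $A$. ∎

**Lemma 4.3.** *Consider a divergent path in $\mathcal L$ of finite $\mathbf h$-length. Along it $s\to0$, and for some $r>0$ the group $\Gamma_r$ is eventually constant and in case 2.*

*Proof.* Both $s$ and $s_2$ converge, and $s\to0$ because the path diverges. If $s_2\to0$, the hull is eventually constant. It is not dihedral by (4.2), so $\log s$ is Lipschitz along the path, which is absurd. Thus $\Gamma_r$ is eventually cyclic for some $r>0$, hence constant. It is elliptic, since otherwise $\log s$ would again be Lipschitz. ∎

### 4.3. Paths of slow growth

Each point of $\mathbb H$ defines a Euclidean norm on $\mathfrak g$, so $f$ gives a metric on the flat $\mathfrak g$-bundle over $X$. For $c\in H^1(\Gamma,\mathfrak g)$, let $\|c\|_X$ be the least $L^2$ norm of a closed form representing $c$.

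**Lemma 4.4.** *Let $c\in V_\rho$.*

(a) *The norm $\|c\|$ is bounded along every divergent $\mathbf h$-geodesic of finite length.*

*Suppose now that $X$ is in case 1 for $r=\epsilon$, and that $s_2(X)<\epsilon/2$.*

(b) *If $\rho(\Gamma_\epsilon)$ is hyperbolic and $x$ lies on its axis, then the axis lifts to $\mathcal L$ through $X$. At distance $t$ along it, $\|c\|=O(1+t)$.*

(c) *If $\rho(\Gamma_\epsilon)$ is parabolic, then the ray from $x$ to its fixed point lifts to $\mathcal L$, and $\|c\|$ is bounded along it.*

*Proof.* (a) By Lemma 4.3, the geodesic ends with the radial motion of Lemma 4.2. By (C1), $c$ is represented by a form that vanishes on $A$. The norm of this form does not change.

For (b) and (c), let $v$ be the invariant Killing field. It lifts to $B(p,\epsilon/2)$, with a four-pronged saddle at $p$. Let $\gamma_1$ be a shortest loop, and $\gamma_2$ a shortest loop outside $\langle\gamma_1\rangle$.

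The open disc in $\tilde X$ with diameter $\gamma_i$ contains no cone point, since otherwise $\gamma_i$ would be a product of two shorter loops. The arc of the $v$-orbit joining the ends of $\gamma_i$ lies in this disc. So both outgoing separatrices return to $p$. The resulting figure eight has a flow-invariant neighbourhood $P$ bounded by closed orbits, and $P$ is the thin pair of pants.

(b) Let $\chi$ be a function on $P$ that is constant on orbits, equal to $1$ near the figure eight and to $0$ near $\partial P$. Replace $f$ by $\exp(t\chi v)f$ over $P$. This moves $x$ along the axis. It preserves $|v|$, and changes the metric by a bi-Lipschitz factor $O(1+t)$. By (C2), $c$ is represented by a form with values in $\mathbb Rv$ over $P$, and the estimate follows.

(c) Put the fixed point at $\infty$ in the upper half-plane. The torus $T\supset P$ is bounded by a closed horocycle. Its complement is a compact smooth hyperbolic surface with parabolic boundary holonomy, so it cannot have convex boundary. It therefore lies below the horocycle.

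The holonomy of $T$ is affine, so it commutes with multiplying imaginary parts by $\lambda\ge1$. Apply this stretch to $f$ over $T$, interpolating monotonically in a horocyclic collar of $\partial T$. This moves $x$ along the vertical ray.

By (C3), $c$ is represented over $T$ by a form
$$\sigma_1\,\partial_w+\sigma_2\,(w-\operatorname{Re}f)\,\partial_w,$$
where $\sigma_2$ is a closed scalar form whose class vanishes on $a$. After subtracting an exact form, $\sigma_2$ is supported in a horocyclic annulus around $a$ and vanishes on horizontal vectors.

A translation is a coboundary in $\mathfrak b$, so the form has a $\mathfrak b$-valued primitive near $\partial T$. Cutting off this primitive by a function of $\operatorname{Im}f$ makes the form vanish on the collar, and $\sigma_2$ still vanishes on horizontal vectors.

The stretch is $\lambda$-quasiconformal. It divides the norm of $\partial_w$ by $\lambda$, preserves that of $(w-\operatorname{Re}f)\partial_w$, and divides $\|\sigma_2\|^2$ by $\lambda$. Both terms stay bounded. ∎

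## 5. Every half-plane contains a degeneration

Fix $\epsilon\le1/10$. Call a branched surface *tame* if $\Gamma_\epsilon$ is trivial, or cyclic with non-elliptic holonomy. This section does not use the hypothesis $[\rho]\in\mathfrak X_N$.

**Proposition 5.1.** *No leaf contains a hyperbolic half-plane consisting of tame surfaces.*

### 5.1. Passing to a limit

Suppose there is such a half-plane. No smaller half-plane lies in $\{s<\epsilon\}$, since $s$ would there be the displacement of a fixed isometry, which is unbounded. So we find surfaces $X_n$ with $s\ge\epsilon$ at the centres of tame balls of radius $n$.

The $X_n$ have a fixed area. A subsequence therefore converges, with base point $p$, to a branched surface which may have cusps. It is obtained by pinching a multicurve and keeping the component of $p$. Its fundamental group injects into that of $X_n$, and moves of the branch point pass to the limit. By (4.1), $s$ stays bounded below along bounded paths. Hence the leaf of the limit is complete and consists of tame surfaces. Call such a leaf *tame*.

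Among the surfaces with a tame leaf, choose a topological type, with genus $h$ and $n$ cusps, for which $3h-3+n$ is minimal. Let $\mathcal K$ be the set of isometry classes of surfaces of this type with a tame leaf. By minimality and the same limiting argument,
$$\mathcal K\cap\{s\ge\delta\}\ \text{ is compact for every }\delta>0.\tag{5.1}$$

For $X\in\mathcal K$, let $\bar X$ be the compact Riemann surface obtained by filling the cusps.

### 5.2. The thin part

**Lemma 5.2.** *If $X\in\mathcal K$ and $s$ is small enough, the shortest loop bounds a compact subsurface. Moreover, every holomorphic form $\omega$ of norm $1$ on $\bar X$ satisfies*
$$|\omega/dz|^2(p)=O(s^{1/3}),$$
*where $f=z^2$ in the disc model centred at $x$.*

*Proof.* The shortest loop $\gamma$ is the only Delaunay edge shorter than $\epsilon$. So $B(p,\epsilon/2)$ is obtained from a ball in the cone of angle $4\pi$ by removing two half-planes at distance $s/2$ from the vertex and gluing their boundaries.

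Since $\gamma$ is not elliptic, its angles at $p$ are $\pi+O(s)$ and $3\pi+O(s)$. The first side is a cylinder of circumference $O(s)$. As $s\to0$, the second side converges to a smooth disc minus its centre.

Let $i(y)$ be the length of the shortest essential loop at $y$, and put $\lambda=\epsilon/10$. On the circle of radius $2\lambda$ about $p$, we have $i<\lambda$ on the first side and $i>\lambda$ on the second. Let $Z$ be the component of $X\setminus B(p,2\lambda)$ on the second side. It suffices to show that $i>\lambda$ on $Z$, for then $Z$ is compact and misses the first side.

Otherwise there is $y\in Z$ with $i(y)=\lambda$. By the area bound, we can choose it at a distance from $p$ bounded by a constant $D$. Move $x$ along the developed image of a shortest segment from $p$ to $y$. This decreases $d(p,y)$ at unit speed and does not affect $B(y,\lambda/2)$. After time at most $D$, we have $d(p,y)=\lambda$.

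The loop at $y$ now gives a simple element of $\Gamma_\epsilon$, which must be a generator. Its holonomy moves $x$ by at most $e^Ds$ and moves $f(y)$ by $\lambda$. For small $s$ this contradicts (4.1).

The form $\omega$ is therefore exact on the annulus $B(p,\epsilon/2)$. Put $E(r)=\int_{B(p,r)}|\omega|^2$. For $Cs\le r\le\epsilon/2$, with $C$ a large constant, the boundary of $B(p,r)$ has length at most $3\pi r$. Apply the planar isoperimetric inequality to a primitive of $\omega$, and then Cauchy–Schwarz:
$$E(r)\le\frac1{4\pi}\Big(\int_{\partial B(p,r)}|\omega|\Big)^2\le\frac{3r}4E'(r).$$
Hence $E(Cs)=O(s^{4/3})$. The mean value inequality on $B(p,s/2)$, where $|z|^2$ ranges up to about $s/4$, gives the estimate. ∎

If $X$ has a cusp, moving $p$ into it makes $s$ arbitrarily small. So Lemma 5.2 shows that $h\ge1$ in all cases.

### 5.3. Hodge norms of integral classes

Let $\Pi$ be the period matrix of $\bar X$ and $Y=\operatorname{Im}\Pi$. Rauch's formula [Rau] reads $\partial_x\Pi=\nu\nu^T$, where $\nu$ is a constant multiple of the vector of values at $p$ of the normalised holomorphic forms. The canonical system has no base point, so $\nu\ne0$.

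The squared Hodge norm of a class $e\in H^1(\bar X,\mathbb R)$ is
$$\Phi_e=\bar\xi^TY^{-1}\xi,\qquad\xi=m+\Pi m',$$
where $(m,m')$ are suitable real coordinates of $e$. Put $u_e=\nu^TY^{-1}\bar\xi$. Differentiating, and using $m'=Y^{-1}(\xi-\bar\xi)/2i$, gives
$$\partial_x\Phi_e=\tfrac i2u_e^2,\qquad\partial_{\bar x}u_e=\tfrac1{2i}(\nu^TY^{-1}\bar\nu)\,\bar u_e .$$
In the metric $\mathbf h$, this yields
$$\Delta\Phi_e=K\,|\nabla\Phi_e|,\tag{5.2}$$
where $K$ is a constant multiple of the Bergman kernel at $p$. By Lemma 5.2, we can fix $\delta<\epsilon$ such that $K<1/2$ on $\{s<\delta\}$.

On $\{s<\epsilon\}$, put $\psi=\sinh(s/2)^{-1/2}$. By (4.1), we have $\Delta\psi\le-\psi/4$ and $|\nabla\psi|\le\psi/2$. So for $t>0$, the function $\Phi_e+t\psi$ has no local minimum in $\{s<\delta\}$. Indeed, at such a point we would have
$$0\le\Delta(\Phi_e+t\psi)\le t\psi\,(K/2-1/4)<0 .$$
Let $\psi_0$ be the value of $\psi$ at $s=\delta$, and redefine $\psi=\psi_0$ on $\{s\ge\delta\}$.

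*Proof of Proposition 5.1.* We construct by induction non-empty closed sets $\mathcal K_j$ of tuples $(X,e_1,\dots,e_j)$. Here $X\in\mathcal K$, the $e_i$ are independent integral classes, and each $\Phi_{e_i}$ is identically equal to a fixed constant $m_i$ on the leaf of $X$. We start with $\mathcal K_0=\mathcal K$.

Let $j<2h$. Consider all extensions of a tuple in $\mathcal K_j$ by an independent integral class $e$. By (5.1) and the discreteness of the lattice, $\Phi_e+t\psi$ attains its minimum on this set. The minimum is attained in $\{s\ge\delta\}$. Letting $t\to0$, we see that $\Phi_e$ itself attains its minimum $m_{j+1}$.

Equation (5.2) can be read as a linear elliptic equation with locally bounded drift. By Hopf's strong minimum principle, $\Phi_e$ is constant on the leaf of a minimiser. This defines $\mathcal K_{j+1}$.

For a tuple in $\mathcal K_{2h}$, we have $u_e=0$ for $2h$ independent classes. Hence $\nu=0$, a contradiction. ∎

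## 6. Hodge theory along a leaf

In this section $[\rho]\in\mathfrak X_N$, and $\mathcal L$ is a leaf with holonomy $\rho$.

### 6.1. A variation of weight three

View $\mathfrak g_{\mathbb C}$ as the space of holomorphic vector fields on $\mathbb{CP}^1$. The order of vanishing at a point of $\mathbb H$ defines a filtration $\mathcal F^2\subset\mathcal F^1\subset\mathcal F^0$, which is a polarised real variation of Hodge structure of weight $2$. Pull it back to $\mathcal Y$ by $f$. Its graded pieces are $L$, $\mathcal O$ and $L^{-1}$, where $L=f^*K_{\mathbb H}$, and its Higgs field is multiplication by $df$.

By a theorem of Deligne [Zuc, §2], the first cohomology of the fibres is a polarised variation of Hodge structure of weight $3$ over $\mathcal L$. Its underlying space is $H^1(\Gamma,\mathfrak g)$, and its Hodge norm is that of §4.3. Its Hodge bundles $\mathcal H_j$, of type $(j,3-j)$, are the hypercohomology of the graded de Rham complex, normed by harmonic representatives. Since $df$ has a single simple zero on $X$,
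$$\mathcal H_3=H^0(L\otimes K_X),\qquad\mathcal H_2=\operatorname{coker}(L\to K_X),\qquad\mathcal H_1=\operatorname{coker}(\mathcal O\to L^{-1}K_X),\qquad\mathcal H_0=H^1(L^{-1}).$$
The middle two are the lines generated by $dz$ and $dz\otimes\partial_w$ at $p$.

Let $\theta_j:\mathcal H_j\to\mathcal H_{j-1}$ be the Higgs field. By duality, $|\theta_3|=|\theta_1|$. The map $\theta_2$ is the connecting map of the complex $L\to\Omega^1_{\mathcal Y}\to L^{-1}\Omega^2_{\mathcal Y}$. Since $df\wedge dz=dx\wedge dz$, the map $\theta_2(\partial_x)$ sends the first generator to a fixed non-zero multiple of the second. Thus **$\theta_2$ is an isomorphism**.

The polarisation pairs the two generators by a residue, so the product of their norms is a universal constant. Hence $|\theta_2(\partial_x)|$ is proportional to the squared norm of the second generator. Its Dolbeault representatives are, up to normalisation, the pairs $(\varphi\,df,\bar\partial\varphi)$, where $\varphi$ is smooth off $p$ and $\varphi-1/z$ is smooth near $p$. In the disc model centred at $x$, we conclude that $|\theta_2(\partial_x)|$ is comparable, with universal constants, to
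$$I(X)=\inf_\varphi\int_X\big(|\varphi|^2+|\bar\partial\varphi|^2\big)\,d\mathrm{Area}.\tag{6.1}$$

Put $h_j=|\theta_j(\partial_x)|^2$. Griffiths' curvature formulas give the following values of $\partial_x\partial_{\bar x}\log\|\sigma\|^2$ for a non-vanishing holomorphic section $\sigma$:

- $h_1-h_2$, for a section of $\mathcal H_2$;
- $h_2-h_1$, for a section of $\mathcal H_1$;
- at least $h_1$, for a section of $\mathcal H_0$ in the image of $\theta_1$.

Consequently
$$\partial_x\partial_{\bar x}\log h_2=2h_2-2h_1,\qquad\partial_x\partial_{\bar x}\log h_1\ge2h_1-h_2 .$$
Define $\mathbf g=4h_2|dx|^2$ and $\beta=h_1/h_2$. Then
$$\operatorname{Curv}(\mathbf g)=\beta-1,\qquad\Delta_{\mathbf g}\log\beta\ge4\beta-3\quad\text{where }\beta>0.\tag{6.2}$$

### 6.2. Completeness

**Proposition 6.1.** *The metric $\mathbf g$ is complete and bounded below by a multiple of $\mathbf h$. Moreover $\beta\le3/4$.*

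*Proof.* We bound $I$ from below in the three cases of Lemma 4.1.

In case 1, let $v$ be a non-elliptic Killing field invariant under $\rho(\Gamma_r)$, with $|v(x)|=1$. Let $\chi$ be a cut-off function supported in $B(p,r/2)$, and put $\omega=\chi\,df/v(f)$. The residue of $\varphi^2\omega$ at $p$ has a fixed non-zero modulus. By Stokes' theorem, this modulus is at most a constant times
$$\int_X2|\varphi||\bar\partial\varphi||\omega|+|\varphi|^2|\bar\partial\omega| .$$
Hence $I\ge c(r)>0$.

In case 2 with $s$ small, use Lemma 4.2. Take $\omega=\chi\,d\zeta/\zeta$, where $\chi$ cuts off between $|f|=r/20$ and $|f|=r/10$. Then $\|\omega\|^2=O(\log(1/s))$ and $\|\bar\partial\omega\|=O(1)$, while $|\omega/dz|^2(p)$ is comparable to $1/s$. Stokes' theorem applied to $\varphi\omega$ gives
$$I\ge\frac{c(r)}{s\log(1/s)}.\tag{6.3}$$
If $s$ is not small, case 1 applies with a smaller radius. So $I\ge c(r)$ in cases 1 and 2.

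Now write $\mathbf g=e^{-2\phi}\mathbf h$. Since $\operatorname{Curv}(\mathbf g)\ge-1$, we have
$$\Delta_{\mathbf h}\phi\ge1-e^{-2\phi}.$$
Choose $C\ge1$ such that $\phi\le C$ in cases 1 and 2 for $r=\epsilon$. Suppose that $\{\phi>C\}$ has a component $U$.

On $U$ we are in case 3, with a fixed hull. Let $\ell$ be its shortest translation length. By (4.2), the group $\Gamma_{\ell/2}$ is trivial or in case 2 throughout $U$. So $\phi$ is bounded above on $U$, and (6.3) shows that $s\ge s_1>0$ on $U$.

Take $X\in U$ with $\phi(X)$ very close to $\sup_U\phi$. For a small $t>0$ fixed in advance, the function $\phi-t\,d(X,\cdot)^2$ then has an interior maximum in $U\cap B(X,s_1/4)$. At that point $\Delta_{\mathbf h}\phi=O(t)$, whereas $\Delta_{\mathbf h}\phi\ge1-e^{-2}$. This contradiction shows that $\phi\le C$ everywhere.

A divergent path of finite $\mathbf g$-length thus has finite $\mathbf h$-length. By Lemma 4.3 and (6.3), the function $\log\log(1/s)$ is $\mathbf g$-Lipschitz along its tail and tends to infinity. This is absurd, so $\mathbf g$ is complete.

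Finally, $\mathbf g$ has curvature at least $-1$, and $\Delta_{\mathbf g}\beta\ge\beta(4\beta-3)$ by (6.2). On a complete manifold with curvature bounded below, the Cheng–Yau maximum principle [CY] shows that a non-negative solution of this inequality is at most $3/4$. ∎

### 6.3. Exponential growth

Decompose a real class $c$ as $c_3+c_2+c_1+c_0$, with $c_1=\bar c_2$ and $c_0=\bar c_3$. Put
$$F=\|c_2\|^2-\|c_3\|^2\le\|c\|^2 .$$

**Proposition 6.2.** *If $c_2$ is not identically zero, there are $X_0\in\mathcal L$ and a $\mathbf g$-half-plane $\Omega$ on which*
$$\|c\|^2\ge F(X_0)\cosh\big(d_{\mathbf g}(X_0,\cdot)/3\big),\qquad F(X_0)>0 .$$

*Proof.* Along a unit speed $\mathbf g$-geodesic, evaluate $\theta$ on the velocity. Then $|\theta_2|=1/2$ and $|\theta_1|=|\theta_3|=\sqrt\beta/2$. Moreover $\theta_2$ is parallel, being a holomorphic section of constant norm of a line bundle.

Flatness of $c$ means that $\dot c_j=-\theta c_{j+1}-\theta^*c_{j-1}$. Therefore
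$$\dot F=-2\operatorname{Re}\langle\theta c_2,c_1\rangle,\qquad\ddot F=\|c_2\|^2+2\operatorname{Re}\langle\theta^2c_3,c_1\rangle+2\operatorname{Re}\langle\theta^2c_2,c_0\rangle .$$
The last two terms change sign when the velocity is turned by a right angle. Their sum is at most $\sqrt\beta\,\|c_2\|\|c_3\|$ in absolute value. Hence
$$|\nabla F|=\|c_2\|^2,\qquad\Delta F=2|\nabla F|,\qquad\ddot F\ge\Big(1-\frac{\sqrt3}2\Big)F\ge\frac F9\quad\text{where }F>0 .$$

We claim that $F$ is not bounded above. Suppose it is, and let $r$ be the distance to a base point. For $t>0$, the function $F-tr$ attains its maximum. This cannot happen where $r>1$, since there we would have $2t=\Delta F\le t\coth1<2t$. Letting $t\to0$, we see that the subharmonic function $F$ attains its maximum on $\{r\le1\}$. It is then constant, so $c_2\equiv0$, a contradiction.

Choose $X_0$ with $F(X_0)>0$. Along each geodesic from $X_0$ with $\dot F(0)\ge0$, we get $F(t)\ge F(X_0)\cosh(t/3)$. These geodesics fill a half-plane. ∎

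**Proposition 6.3.** *If $c_2\equiv0$, then $c$ is pulled back from $H^1(\rho(\Gamma),\mathfrak g)$. If moreover $\rho(\Gamma)$ is dense, then $c=0$.*

*Proof.* The flatness equations show that $c_3$ is flat. It is represented on each fibre by a holomorphic $\mathcal F^2$-valued $1$-form. Fix a cocycle for $c_3$. The corresponding equivariant primitives are unique, and they define a holomorphic map $P:\tilde{\mathcal Y}\to\mathfrak g_{\mathbb C}$.

Let $\dot P$ be the derivative of $P$ with respect to $x$, with $f$ held fixed. On each fibre, $\dot P$ is a meromorphic section of the flat bundle. Its derivative takes values in $\mathcal F^2$, and so does its polar part at $p$.

The image of $\dot P$ in $\mathcal F^0/\mathcal F^1=L^{-1}$ is holomorphic, so it vanishes because $\deg L=2g-3>0$. The Higgs field is generically injective on $\mathcal F^1/\mathcal F^2$ and on $\mathcal F^2$. Since $d\dot P$ takes values in $\mathcal F^2$, we get successively $\dot P\in\mathcal F^2$ and $\dot P=0$.

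As $f$ is a submersion on $\tilde{\mathcal Y}$, this means that locally $P=P_0\circ f$, even at the branch points. Every path in $\mathbb H$ lifts to $\tilde X$, so $P_0$ continues analytically to all of $\mathbb H$. Its equivariance shows that the cocycle factors through $\rho(\Gamma)$, which proves the first assertion for $c=c_3+\bar c_3$.

The form $dP_0$ is a $\rho(\Gamma)$-invariant holomorphic quadratic differential on $\mathbb H$. If $\rho(\Gamma)$ is dense, it is $G$-invariant, hence zero. ∎

## 7. Orbits in co-Euler class 1

We now combine the growth of Section 6 with the degenerations of Sections 4 and 5.

### 7.1. Rigidity

**Theorem 7.1.** *Let $[\rho]\in\mathfrak X_N$. Every class in $V_\rho$ is pulled back from $H^1(\rho(\Gamma),\mathfrak g)$. If $\rho(\Gamma)$ is dense, then $V_\rho=0$.*

*Proof.* Choose a leaf $\mathcal L$ with holonomy $\rho$, which exists by [DT]. Let $c\in V_\rho$. By Proposition 6.3, it suffices to show that $c_2\equiv0$. Suppose not, and let $\Omega$ be the half-plane of Proposition 6.2. We will find a tame half-plane inside it.

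*Step 1: $\Omega$ contains a half-plane for $\mathbf h$.* Identify $\mathcal L$ and $\mathbb H$ with the unit disc. The metric $\mathbf g$ is complete, with curvature between $-1$ and $-1/4$. By the Schwarz lemma [Yau], it is bi-Lipschitz to the Poincaré metric. So $\Omega$ contains a Euclidean neighbourhood in $\mathcal L$ of a boundary arc.

By Fatou's theorem, the bounded function $x$ has a radial limit $x_\infty$ at some interior point of this arc. Let $(W_n)$ be convex subsets of $\mathbb H$ shrinking to $x_\infty$: discs if $x_\infty\in\mathbb H$, half-planes otherwise. Let $U_n$ be the component of $x^{-1}(W_n)$ containing the tail of the radius.

Koebe's lemma [Pom, Corollary 9.1] says that a bounded holomorphic function is constant if it tends to a constant along a sequence of arcs whose diameters are bounded below. Hence $U_n\subset\Omega$ for large $n$.

By Lemma 4.4(a) and the completeness of $\mathbf g$, the set $\Omega$ contains no divergent $\mathbf h$-geodesic of finite length. So geodesics of $W_n$ lift to $U_n$, and $x:U_n\to W_n$ is an isometry. If $x_\infty$ were in $\mathbb H$, the radius would converge in $\mathcal L$. Thus $U=U_n$ is a hyperbolic half-plane. Since $\mathbf g$ dominates a multiple of $\mathbf h$, the norm $\|c\|$ grows exponentially along every ray in $U$.

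Choose half-planes $U\supset U'\supset U''$ whose boundaries have a common perpendicular. Put $\partial U'$ at distance $2$ from $\partial U$, and $\partial U''$ at a large distance $D$ from $\partial U'$.

*Step 2: on $U'$ we are in case 1 of Lemma 4.1 for $r=\epsilon$.* Let $s_{\rm ell}$ be the least length of a loop with elliptic holonomy. In cases 2 and 3 we have $s_{\rm ell}<\epsilon$.

When $s_{\rm ell}<\epsilon$, it is realised by a saddle connection, because the non-elliptic elements of $\rho(\Gamma_\epsilon)$ form a subgroup. Moving $x$ towards the fixed point of that loop decreases $s_{\rm ell}$ at a rate of at least $2\sin(\pi/N)>1/N$.

Suppose $s_{\rm ell}(X)<\epsilon$ at some $X\in U'$. The function $s_{\rm ell}+d(X,\cdot)/N$ then has an interior minimum on the closed unit ball about $X$, at a point where $s_{\rm ell}<\epsilon$. This contradicts the rate just found.

*Step 3: $s_2\ge\epsilon/2$ on $U''$.* Suppose $s_2(X)<\epsilon/2$ for some $X\in U''$. Move $x$ along the geodesic towards the axis, or towards the parabolic fixed point, of $\rho(\Gamma_\epsilon)$. As long as we stay in $U'$, the thin pair of pants is constant and $s_2$ decreases. By (4.1) and the description of $|v|$, after time $t$ the quantity $\sinh(s/2)$ has been divided by at least $\cosh t$.

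If the path stays in $U'$, Lemma 4.4(b) or (c) gives a ray in $U$ along which $\|c\|$ grows at most linearly. In case (b), we use that one of the two halves of the axis stays in $U$. This contradicts Step 1.

So the path leaves $U'$. Before doing so, it meets a compact subset of $U'$ that does not depend on $D$, after a time $D-O(1)$. At that point $s=O(e^{-D})$, which is impossible for large $D$.

By Steps 2 and 3, $U''$ consists of tame surfaces for the constant $\epsilon/2$. This contradicts Proposition 5.1. ∎

**Corollary 7.2.** *Let $[\rho]\in\mathfrak X_N$. If $\rho(\Gamma)$ is dense, then $[\rho]$ is isolated in $\mathfrak X_N$ and its traces are algebraic. If $\rho(\Gamma)$ is discrete, then near $[\rho]$ the set $\mathfrak X_N$ is a submanifold of dimension at most $6g-8$, consisting of representations with discrete image.*

*Proof.* Finitely many of the conditions of §3.3 suffice to define $V_\rho$, and they all hold on $\mathfrak X_N$ near $[\rho]$.

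If the image is dense, then $V_\rho=0$. So $[\rho]$ is an isolated solution of finitely many polynomial equations over $\mathbb Q$, and its traces are algebraic.

Suppose $\Lambda=\rho(\Gamma)$ is discrete. By Weil's theorem [Wei], the small deformations of $\Lambda$ are discrete and faithful, and they form a manifold $M$ with tangent space $H^1(\Lambda,\mathfrak g)$. Composing with $\rho$ embeds $M$ in $\mathfrak X_N$. The Zariski tangent space to our finitely many conditions is $V_\rho$, which is contained in $T_{[\rho]}M$. By the implicit function theorem, $\mathfrak X_N=M$ near $[\rho]$.

Finally, the $\Lambda$-invariant quadratic differentials inject into $H^0(L\otimes K_X)$, which has complex dimension $3g-4$. So $\dim M\le6g-8$. ∎

### 7.2. Proof of the Main Theorem

Put $\mathfrak E=\bigcup_N\mathfrak X_N$. By Corollary 7.2, it is contained in a countable union of submanifolds of codimension at least $2$. So every closed subset of $\mathfrak X$ contained in $\mathfrak E$ has a connected and dense complement.

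Suppose $\rho$ has an irrational curve. By Corollary 2.2, the interior $O$ of its orbit closure is non-empty. The boundary $\partial O$ is closed, invariant and nowhere dense, so Corollary 2.2 also gives $\partial O\subset\mathfrak E$. Hence $\mathfrak X\setminus\partial O$ is connected and equals $O$. The orbit is dense.

Suppose now that $[\rho]\in\mathfrak X_N$. If the image is a cocompact lattice, its traces form a closed discrete subset of $\mathbb R$, so the orbit is closed and discrete.

If the image is dense, the traces are algebraic by Corollary 7.2, which leaves countably many classes. An accumulation point of the orbit would be a non-isolated point of $\mathfrak X_N$. It would have discrete image, and so would the nearby points of the orbit. This is false, so the orbit is closed and discrete.

Finally, a faithful representation in $\mathfrak X_N$ would have no elliptic curve and no thin pair of pants. Then $V_\rho$ would be the whole tangent space, whereas its dimension is at most $6g-8$. ∎

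### 7.3. Proof of the Corollary

The set $\mathfrak E$ is the union of the closed orbits. Let $\mu$ be an invariant Radon measure with $\mu(\mathfrak E)=0$. For each curve $\gamma$, unique ergodicity of irrational rotations shows that $\mu$ is invariant under the twist flow of $\gamma$ on the set where $\gamma$ is irrational.

We claim that $\mu$ vanishes on every submanifold $Z$ of positive codimension. If not, Proposition 2.1 and the countability of the set of curves give a curve $\gamma$ and a subset of $Z$ of positive measure on which $\gamma$ is irrational and its twist vector is transverse to $Z$. The flow then produces uncountably many disjoint sets of equal positive measure, which is impossible.

In particular, the set where a given curve is elliptic of finite order is null, provided its trace is not constant. So near any point outside $\mathfrak E$, the measure $\mu$ is invariant under $6g-6$ independent Hamiltonian flows. It is therefore locally a constant multiple of the symplectic measure.

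The open set where this holds has its complement in $\mathfrak E$. It is thus connected and of full measure, so the constant is global. An ergodic measure carried by $\mathfrak E$ is carried by a single orbit, because these orbits are closed. ∎

**Remark 7.3.** Here is a closed orbit with dense image in genus $2$. Let $\phi$ be the golden ratio and $\sigma$ the Galois involution of $\mathbb Z[\phi]$. Send standard generators to
$$a_1\mapsto\begin{pmatrix}2&1\\1&1\end{pmatrix},\quad b_1\mapsto\begin{pmatrix}2&-1\\-1&1\end{pmatrix},\quad a_2\mapsto\begin{pmatrix}1&6/\phi\\0&1\end{pmatrix},\quad b_2\mapsto\begin{pmatrix}\phi&3\phi\\0&1/\phi\end{pmatrix}.$$
The two commutators act as $w\mapsto w+6$ and $w\mapsto w-6$. By (P4) the volume is $\pm2\pi$, and we can fix its sign by a reflection. The image contains the translations by $6$ and $6/\phi$, so it is dense.

The hyperelliptic involution $\iota$ inverts each generator and then conjugates it, by $b_1a_1$ on the first handle and by $a_2b_2$ on the second. A direct computation shows that $\rho\circ\iota$ is the conjugate of $\rho^\sigma$ by $w\mapsto w-3$.

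Since $\iota$ is central in $\mathrm{MCG}(S)$, on any bounded part of the orbit the trace of a given element and its Galois conjugate are both bounded. These traces lie in $\mathbb Z[\phi]$, so every bounded part of the orbit is finite.
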